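\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}^2}
\def\cH{{\mathscr H}}
\def\cN{{\mathscr N}}
\def\cD{{\mathscr D}}
\def\cG{{\mathscr G}}
\def\cL{{\mathscr L}}
\def\cR{{\mathscr R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\bn{\bar\nabla}
\def\wQ{\widetilde Q}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Stability and uniqueness of the 't Hooft--Polyakov monopole for every Higgs coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 't Hooft--Polyakov monopole is stable for every Higgs coupling $\lambda>0$, with no symmetry assumption on the perturbations. The second variation of the Yang--Mills--Higgs energy is coercive modulo translations and gauge transformations, and the monopole is a strict local minimizer modulo these symmetries. To our knowledge, this was known rigorously only for $\lambda=0$. The main tool is a weighted Hardy equality on the product of the half-line with a graph of five vertices. We also show that the monopole is the only solution of its radial equations, and that the electroweak monopole of Cho and Maison is linearly stable for all Higgs masses and mixing angles.
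\end{abstract}

\maketitle

\section{Introduction}

In 1974, 't Hooft \cite{tH} and Polyakov \cite{P} discovered that a non-abelian gauge theory can carry smooth magnetic monopoles of finite energy. Identify $\mathfrak{su}(2)$ with $(\R^3,\times)$. For maps $A_1,A_2,A_3,\phi:\R^3\to\R^3$, put $D_i=\p_i+A_i\times$ and $F_{ij}=\p_iA_j-\p_jA_i+A_i\times A_j$. The Yang--Mills--Higgs energy with coupling $\lambda\ge0$ is
\begin{equation}\label{E}
E(A,\phi)=\frac12\int_{\R^3}\Big(\sum_{i<j}|F_{ij}|^2+\sum_i|D_i\phi|^2+\frac\lambda2(|\phi|^2-1)^2\Big)dx.
\end{equation}
With $r=|x|$ and $n=x/r$, the monopole is the critical point $U=(A,\phi)$ given by
\begin{equation}\label{U}
A=(K(r)-1)\,n\times dn,\qquad \phi=h(r)\,n,
\end{equation}
where $(K,h)$ solves the following problem with $\kappa=1$:
\begin{equation}\label{ode}
\begin{cases}
r^2K''=K(K^2-1)+r^2h^2K,& K(0)=1,\quad K(\infty)=0,\\[2pt]
(r^2h')'=\frac2\kappa K^2h-\lambda r^2(1-h^2)h,\quad& h(0)=0,\quad h(\infty)=1.
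\end{cases}
\end{equation}
For each $\lambda>0$, there is a solution for which $U$ is smooth on $\R^3$ and has finite energy, see Tyupkin--Fateev--Shvarts \cite{TFS} and Rawnsley \cite{R}. The books \cite{JT,MS,Y} describe the large literature on the subject.

\medskip
Is the monopole stable? Its topological charge does not answer this question. The solution is obtained by minimizing $E$ among the fields \eqref{U} only, and a perturbation which breaks the spherical symmetry might lower the energy without changing the charge.

When $\lambda=0$, the solution is explicit \cite{PS} and minimizes the energy in its topological class by Bogomolny's identity \cite{Bo}. The second variation in that case was studied by Weinberg \cite{W}, Taubes \cite{T} and Stuart \cite{S}, and Maison \cite{M} proved uniqueness for the radial problem. For $\lambda>0$, Bogomolny's bound is not attained and no formula for $(K,h)$ is known. Baacke \cite{Ba} decomposed the second variation into partial waves and found numerically no unstable mode. The corresponding problem for the vortices of the abelian Higgs model was solved by Gustafson--Sigal \cite{GS}. For the monopole with $\lambda>0$, we know of no proof of stability, nor of uniqueness for \eqref{ode}.

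\medskip
The purpose of this paper is to settle both questions. For $v\in\R^3$, write $v^n=n\cdot v$ and $v^T=v-v^nn$. Let $\cH$ be the Hilbert space of perturbations $\Psi=(a,\eta)\in H^1_{\rm loc}$ of $(A,\phi)$ such that
$$
\|\Psi\|^2:=\int_{\R^3}\Big(|\nabla\Psi|^2+\frac{|\Psi|^2}{r^2}+|a^T|^2+|\eta|^2\Big)dx<\infty.
$$
The component $a^n$ describes the massless photon, so it is not required to be in $L^2$. Denote the second variation by $Q(\Psi)=\frac{d^2}{dt^2}E(U+t\Psi)|_{t=0}$. Gauge transformations and translations generate the perturbations
$$
\cD\e=(D\e,\phi\times\e),\quad \e\in C_c^\infty(\R^3,\R^3),\qquad\mbox{and}\qquad \Psi_y=(F(y,\cdot),D_y\phi),\quad y\in\R^3.
$$
Let $\cN$ be their closed linear span in $\cH$.

\begin{thm}\label{thm1}
For every $\lambda>0$, there is $c>0$ such that
\begin{equation}\label{main}
Q(\Psi)\ge c\,\dist(\Psi,\cN)^2,\quad\forall\;\Psi\in\cH.
\end{equation}
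Moreover, $Q(\Psi)=0$ if and only if $\Psi\in\cN$.
\end{thm}

This has a nonlinear counterpart. Let $\Gamma$ be the group generated by translations and smooth gauge transformations, and set $d(\Psi)=\inf_{g\in\Gamma}\|g\cdot(U+\Psi)-U\|$.

\begin{thm}\label{thm2}
For every $\lambda>0$, there are $c,s_0>0$ such that
$$
E(U+\Psi)\ge E(U)+c\,d(\Psi)^2,\quad\forall\;\Psi\in\cH,\ \|\Psi\|\le s_0.
$$
\end{thm}

Our uniqueness result requires no assumption of sign or of minimality.

\begin{thm}\label{thm3}
Let $\lambda>0$ and $\kappa\ge1$. Then \eqref{ode} has at most one solution in $C[0,\infty)\cap C^2(0,\infty)$. It satisfies
\begin{equation}\label{signs}
0<K<1,\qquad 0<h<1,\qquad h'>0,\qquad 0<-K'<hK\qquad\mbox{in }(0,\infty).
\end{equation}
\end{thm}

We allow $\kappa\neq1$ because $\kappa=4$ gives the monopole found by Cho--Maison \cite{CM} in the Weinberg--Salam model; see \cite{Y} for the existence theory. Its stability was obtained numerically by Gervalle--Volkov \cite{GV}. The model is recalled in section 6.

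\begin{thm}\label{thm4}
For every positive Higgs mass and every mixing angle in $(0,\frac\pi2)$, the second variation of the electroweak energy at the Cho--Maison monopole is nonnegative on all smooth perturbations with compact support in $\R^3\setminus\{0\}$.
\end{thm}

We follow the strategy used by Huang--Ye \cite{HY} for sharp discrete Hardy--Rellich inequalities. They obtain the first order inequality from an exact equality, the weighted ground state transform on a graph (see also \cite{KPP}), and then reduce the higher cases to that one. Here the vertices of the graph are the components of a perturbation, and the higher cases are the higher angular momenta.

The equality takes the following form. Consider a finite graph with edge weights $c_{ik}(r)=c_{ki}(r)\ge0$, $c_{ii}=0$, constant vertex weights $V_i>0$ and potentials $d_i(r)$. Put
$$
(\cL f)_i=-V_ir^2f_i''+d_if_i-\sum_kc_{ik}f_k.
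$$
If all $f_i$ are positive, then for any $u_i\in C_c^\infty(0,\infty)$,
\begin{equation}\label{gst}
\int_0^\infty\Big[\sum_i\Big(V_iu_i'^2+\frac{d_i}{r^2}u_i^2\Big)-\frac2{r^2}\sum_{i<k}c_{ik}u_iu_k\Big]dr
=\int_0^\infty\Big[\sum_i\frac{(\cL f)_i}{r^2f_i}u_i^2+\cR(f,u)\Big]dr,
\end{equation}
where
$$
\cR(f,u)=\sum_iV_if_i^2\Big|\Big(\frac{u_i}{f_i}\Big)'\Big|^2+\sum_{i<k}\frac{c_{ik}}{r^2}\bigg(\sqrt{\frac{f_k}{f_i}}\,u_i-\sqrt{\frac{f_i}{f_k}}\,u_k\bigg)^2\ge0.
$$
To see this, expand the squares on the edges and integrate $f_i^2|(u_i/f_i)'|^2=u_i'^2+u_i^2f_i''/f_i-(u_i^2f_i'/f_i)'$.

\medskip
The main observation is that, in the background gauge and in a suitable basis, the block of the second variation which contains the translations has the form \eqref{gst}. Its graph has five vertices and seven edges, and both the edge weights and the components of $\Psi_y$ are positive by \eqref{signs}. The blocks of the same parity and higher angular momentum dominate this one. For the opposite parity we use a second equality, of Bogomolny type, in which $h$ is replaced by $-K'/K$.

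Using the translation mode as a positive ground state, and comparing the other angular momenta with it, is an idea from the study of vortices, see Mironescu \cite{Mi} and Gustafson--Sigal \cite{GS}. Related Hardy decompositions were applied to liquid crystals by Ignat--Nguyen--Slastikov--Zarnescu \cite{INSZ}.

\medskip
Theorem \ref{thm3} is proved in section 2. We compute the second variation in section 3 and show that it is nonnegative in section 4. Theorems \ref{thm1} and \ref{thm2} are proved in section 5, and Theorem \ref{thm4} in section 6.

\section{Monotonicity and uniqueness of the profiles}

Let $\lambda>0$, $\kappa\ge1$, and let $(K,h)$ be any solution of \eqref{ode}. Throughout the paper,
$$
H=rh,\qquad \Lambda=\lambda r^2(1-h^2),\qquad \sigma=\frac2\kappa K^2-\Lambda,\qquad G=K-rK',
$$
so that $(r^2h')'=\sigma h$. By the maximum principle, $|K|\le1$ and $|h|\le1$.

We first record the behavior at both ends. At infinity, $K''=(1+o(1))K$, and $v=r(1-h)=o(r)$ solves $v''=\lambda h(1+h)v-2K^2h/(\kappa r)$. By comparison, $K$ and $1-h$ decay exponentially, and the equations give the same for all their derivatives.

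Near the origin, $w=1-K\ge0$ satisfies
\begin{equation}\label{eqw}
r^2w''=K(1+K)w-H^2K\ge w-r^2.
\end{equation}
Comparison with a multiple of $r^{3/2}$ gives $w=O(r^{3/2})$. Define $\delta\in(0,1]$ by $\delta(\delta+1)=2/\kappa$. Then $\sigma=\delta(\delta+1)+O(r^{3/2})$, so the linear equation for $h$ has a basis of solutions behaving like $r^\delta$ and $r^{-1-\delta}$. Thus $h=O(r^\delta)$, and $r^2w''-2w=O(r^3+r^{2+2\delta})$. By variation of constants,
\begin{equation}\label{origin}
|h|+r|h'|=O(r^\delta),\qquad |1-K|+r|K'|=O(r^2)\qquad\mbox{as }r\to0.
\end{equation}

\subsection{Proof of \eqref{signs}} We proceed in five steps.

\smallskip\noindent
{\it Step 1: $h>0$.} Suppose that $h(r_1)=0$ with $r_1>0$. Then $h'(r_1)\ne0$. Since $-HH''\le\lambda H^2$ and $H(0)=H(r_1)=0$, Wirtinger's inequality gives $\lambda r_1^2\ge\pi^2$. The function $P=h'^2-\frac\lambda2(1-h^2)^2$ vanishes at infinity, and
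$$
P'=-\frac4rh'^2+\frac{4K^2}{\kappa r^2}hh'\le\frac1{r^3}.
$$
Hence
\begin{equation}\label{Plow}
P(r_1)\ge-\frac1{2r_1^2}\ge-\frac\lambda{18}.
\end{equation}
Let $r_0\in(0,r_1)$ be the last zero of $h'$ before $r_1$. On $(r_0,r_1)$ we have $hh'<0$, so $P'\le-4h'^2/r_1$ and $P\ge-\lambda/18$. At the points of $[r_0,r_1]$ where $|h|\le\frac12$, this gives $h'^2\ge\lambda(\frac9{32}-\frac1{18})>\frac\lambda9$. Therefore $|h(r_0)|>\frac12$ and $\int_{r_0}^{r_1}h'^2\ge\sqrt\lambda/6$. As $P(r_0)\le0$, we get
$$
P(r_1)\le-\frac{2\sqrt\lambda}{3r_1}\le-\frac{2\pi}{3r_1^2},
$$
which contradicts \eqref{Plow}.

\smallskip\noindent
{\it Step 2: $H'>0$.} This is clear where $h'\ge0$. Let $(r_-,r_+)$ be a component of $\{h'<0\}$. Step 1 and the boundary conditions give $0<r_-<r_+<\infty$. From $h''(r_-)\le0\le h''(r_+)$, we obtain
\begin{equation}\label{dip}
\frac2\kappa K(r_-)^2\le\Lambda(r_-)<\Lambda(r_+)\le\frac2\kappa K(r_+)^2\le2.
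\end{equation}
Let $k=\pi/(2r_+)$. On $(r_-,r_+)$ we have $\lambda(1-h^2)\le2/r_+^2<k^2$, hence $H''+k^2H>0$. So $H'\sin kr-kH\cos kr$ increases there. Its value at $r_-$ is $h(r_-)(\sin kr_--kr_-\cos kr_-)>0$. Consequently,
\begin{equation}\label{cot}
\frac{rH'}H>\frac{\pi r}{2r_+}\cot\frac{\pi r}{2r_+}>0\quad\mbox{in }(r_-,r_+).
\end{equation}

\smallskip\noindent
{\it Step 3: $K'<0$ in $(0,R)$, where $R\in(0,\infty]$ is the first zero of $K$.} Write $r^2K''=\Theta K$ with $\Theta=H^2+K^2-1$. By Step 2, $\Theta'>0$ wherever $K>0$ and $K'\ge0$. Suppose that $K'(r_1)\ge0$ for some $r_1\in(0,R)$. If $\Theta(r_1)\ge0$, the inequalities $K,K',\Theta>0$ hold just after $r_1$ and persist for all larger $r$. This contradicts $K(\infty)=0$. If $\Theta(r_1)<0$, the inequalities $K'>0>\Theta$ hold just before $r_1$ and persist down to $0$. This contradicts $K(0)=1\ge K(r_1)$.

\smallskip\noindent
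{\it Step 4: $R=\infty$.} Otherwise $K'(R)<0$, and $K'$ has a first zero $R_1>R$. Since $K(R_1)<0\le K''(R_1)$, we have $\Theta(R_1)\le0$, so $H(R)<H(R_1)\le1$.

By \eqref{dip} and Step 3, any component $(r_-,r_+)$ of $\{h'<0\}$ has $r_+>R$. As $t\cot t$ decreases from $1$ on $(0,\frac\pi2)$, \eqref{cot} shows that $rH'/H\ge\frac{\pi r}{2R}\cot\frac{\pi r}{2R}$ in all of $(0,R)$. Hence $H\le\sin\frac{\pi r}{2R}$ there. Now $z=-rK'$ satisfies
$$
rz'=z+K(1-K^2)-H^2K,\qquad r\Big[z^2-\frac12(1-K^2)^2\Big]'=2z^2-2zH^2K\ge-\frac12H^4.
$$
Integrating the second relation, we find
$$
z(R)^2\ge\frac12-\frac12\int_0^{\pi/2}\frac{\sin^4t}t\,dt\ge\frac12-\frac12\int_0^{\pi/2}\sin^3t\,dt=\frac16>\frac4{27}.
$$
On $[R,R_1]$ we have $-1\le K\le0$, so $rz'\ge z-\sqrt{4/27}$. Thus $z$ increases on this interval, which contradicts $z(R_1)=0$.

\smallskip\noindent
{\it Step 5: $h'>0$ and $-K'<hK$.} We now know that $K$ is positive and decreasing. So \eqref{dip} is impossible, and $h'\ge0$. At a zero of $h'$ we would have $h''=0$ and $r^2h'''=\frac4\kappa KK'h-2\lambda r(1-h^2)h<0$, which cannot happen at a minimum of $h'$. Hence $h'>0$ and $h<1$.

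Finally, $X=hK+K'$ and $Z=r^2h'-1+K^2$ vanish at $0$, and
$$
X'=hX+\frac K{r^2}Z,\qquad Z'=\sigma h+2KK'<2KX.
$$
At the left end of a component of $\{X<0\}$, we have $X=0$ and $Z\le0$. Then $Z<0$ and $X'<0$ throughout the component. So the component is unbounded, and this contradicts $X(\infty)=0$. Hence $X\ge0$. At a positive zero of $X$ we would have $X'=Z=0$ and $X''=KZ'/r^2<0$, which is impossible. This proves \eqref{signs}. \qed

\subsection{Uniqueness} We apply Serrin's sweeping method to the dilations. Let $(K_1,h_1)$ and $(K_2,h_2)$ be two solutions. For $t\ge1$, put $\bar K(r)=K_1(tr)$, $\bar h(r)=h_1(tr)$, $u=K_2-\bar K$ and $v=\bar h-h_2$. Then $u$ and $v$ vanish at $0$ and at $\infty$, and
\begin{equation}\label{sweep}
\begin{split}
-r^2u''+\alpha_1u-\beta_1v&=(t^2-1)r^2\bar h^2\bar K,\\
-(r^2v')'+\alpha_2v-\beta_2u&=(t^2-1)\lambda r^2\bar h(1-\bar h^2),
\end{split}
\end{equation}
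where
\begin{align*}
\alpha_1&=K_2^2+K_2\bar K+\bar K^2-1+r^2h_2^2,&\beta_1&=r^2\bar K(h_2+\bar h)>0,\\
\alpha_2&=\tfrac2\kappa K_2^2+\lambda r^2(h_2^2+h_2\bar h+\bar h^2-1),&\beta_2&=\tfrac2\kappa\bar h(K_2+\bar K)>0.
\end{align*}
By \eqref{sweep}, $\min(u,v)$ cannot attain a negative minimum at a point where $\alpha_1>\beta_1$ and $\alpha_2>\beta_2$. These two inequalities hold for $r\ge R$, with some $R$ independent of $t\ge1$. They also hold for $r\le\rho$, with some $\rho>0$ which is uniform for bounded $t$.

Call $t$ admissible if $u,v\ge0$ in $(0,\infty)$. We claim that large $t$ are admissible. It suffices to check this on $(0,R]$. For any solution, \eqref{ode} and the equality in \eqref{eqw} give
$$
\big(r^{2\delta+2}(h/r^\delta)'\big)'=r^\delta\big(\sigma-\tfrac2\kappa\big)h\le0,\qquad \big(r^4(w/r^2)'\big)'=r^2w''-2w\le0.
$$
So $h/r^\delta$ and $(1-K)/r^2$ are nonincreasing, and they are bounded by \eqref{origin}. Choose $M$ with $h_1(M)\ge h_2(R)$ and $K_1(M)\le K_2(R)$. If $r\le R$ and $tr\ge M$, then $u,v\ge0$ by monotonicity. If $tr\le M$ and $t$ is large, then
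$$
\bar h(r)\ge\Big(\frac{tr}M\Big)^\delta h_1(M)\ge h_2(r),\qquad 1-\bar K(r)\ge\Big(\frac{tr}M\Big)^2(1-K_1(M))\ge1-K_2(r).
$$
The claim follows.

Let $t_*\ge1$ be the least admissible value, and suppose $t_*>1$. The right hand sides of \eqref{sweep} are then positive, so neither $u$ nor $v$ has an interior zero. Hence $u,v>0$ on $[\rho,R]$ for $t$ slightly below $t_*$, and such $t$ are admissible, a contradiction. Thus $t_*=1$, that is, $K_1\le K_2$ and $h_1\ge h_2$. Exchanging the two solutions completes the proof of Theorem \ref{thm3}. \qed

\section{The second variation in spherical components}

For $\kappa\ge1$, the field \eqref{U} is a critical point in $\R^3\setminus\{0\}$ of the gauge invariant functional
\begin{equation}\label{Ek}
E_\kappa(A,\phi)=\frac12\int\Big(\sum_{i<j}|F_{ij}|^2+|D\phi|^2+(\kappa-1)\big|\nabla|\phi|\big|^2+\frac{\kappa\lambda}2(|\phi|^2-1)^2\Big)dx.
\end{equation}
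Let $Q_\kappa$ be its second variation, so that $Q_1=Q$. Partial wave decompositions of such forms appear in \cite{Ba,GV}. We derive ours in full, since the signs are essential.

\subsection{The background gauge} Let $\Psi=(a,\eta)\in C_c^\infty(\R^3\setminus\{0\})$. Write $a_4=\eta$, $D_4=\phi\times$ and $F_{i4}=-F_{4i}=D_i\phi$. The indices $k,l$ below run from $1$ to $4$. Using $|\phi+\eta|=h+\eta^n+|\eta^T|^2/(2h)+O(|\eta|^3)$ and $(r^2h')'=\sigma h$, we get
\begin{equation}\label{Q}
Q_\kappa(\Psi)=\int\Big[\sum_{k<l}\Big(|D_ka_l-D_la_k|^2+2F_{kl}\cdot(a_k\times a_l)\Big)+P_\kappa(\eta)\Big]dx,
\end{equation}
with
$$
P_\kappa(\eta)=(\kappa-1)|\nabla\eta^n|^2+\frac{\sigma-2K^2}{r^2}|\eta^T|^2+\kappa\lambda(3h^2-1)(\eta^n)^2.
$$
Let $\cG\Psi=\sum_kD_ka_k$. Since $[D_k,D_l]=F_{kl}\times$, integration by parts yields
\begin{equation}\label{wQ}
\wQ_\kappa(\Psi):=Q_\kappa(\Psi)+\|\cG\Psi\|_{L^2}^2=\int\Big[\sum_{k,l}|D_ka_l|^2+4\sum_{k<l}F_{kl}\cdot(a_k\times a_l)+P_\kappa(\eta)\Big]dx.
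\end{equation}

By section 2, $A$ is Lipschitz, $|A|\le C/(1+r)$, $|F_{kl}|\le C/r^2$ and $\sigma$ is bounded. So both forms are continuous on $\cH$. Fix radial cutoffs $\vartheta_m\in C_c^\infty(0,\infty)$, equal to $1$ on $[1/m,m]$, with $0\le\vartheta_m\le1$ and $|\vartheta_m'|\le C/r$. Then $\vartheta_m\Psi\to\Psi$ for every $\Psi\in\cH$, and $C_c^\infty(\R^3\setminus\{0\})$ is dense in $\cH$.

If $\e\in C_c^\infty(\R^3,\R^3)$, then $\cD\e\in\cH$ by \eqref{origin}. By gauge invariance, $\cD\e$ solves the linearized equations away from the origin. Hence, by density,
\begin{equation}\label{inv}
Q_\kappa(\Psi+\cD\e)=Q_\kappa(\Psi),\quad\forall\;\Psi\in\cH,\ \e\in C_c^\infty(\R^3,\R^3).
\end{equation}

\subsection{Tensors on the sphere} Let $\bn$ and $\dv$ be the covariant derivative and the divergence on the unit sphere. For a tangent vector $X\perp n$, put $JX=n\times X$. We write
$$
r\,a(X)=NX+\la\beta,X\ra n,\qquad r\,a(n)=\zeta+\alpha n,\qquad r\eta=\theta+\chi n.
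$$
For each $r$, the components $\alpha,\chi$ are functions on $\Sp$, the components $\beta,\zeta,\theta$ are tangent vector fields, and $N$ is a field of endomorphisms of $T\Sp$. For an $\R^3$-valued map $v$, \eqref{U} gives
\begin{equation}\label{DX}
rD_Xv=\bn_Xv^T+Kv^nX+\big(\bn_Xv^n-K\la v^T,X\ra\big)n.
\end{equation}
The same rule with $K=1$ applies to the spatial index of $a$. So, with $X'$ a second tangent vector, the six components of $rD_X(r\Psi)$ are
\begin{align*}
&(\bn_XN)X'+K\la\beta,X'\ra X+\la X,X'\ra\zeta,&&\bn_X\beta-KN^tX+\alpha X,\\
&\bn_X\zeta+K\alpha X-NX,&&\bn_X\alpha-\la K\zeta+\beta,X\ra,\\
&\bn_X\theta+K\chi X,&&\bn_X\chi-K\la\theta,X\ra.
\end{align*}
Let $\mathcal S=|\bn N|^2+|\bn\beta|^2+|\bn\zeta|^2+|\bn\alpha|^2+|\bn\theta|^2+|\bn\chi|^2$, and let $\dv N=\sum_i(\bn_{e_i}N)e_i$ in an orthonormal tangent frame. Up to a divergence on $\Sp$, the sum of the squares of the six components is
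\begin{equation}\label{ang}
\begin{split}
&\mathcal S+(1+K^2)(|N|^2+2\alpha^2)+(1+2K^2)|\beta|^2+(2+K^2)|\zeta|^2+K^2(|\theta|^2+2\chi^2)\\
&\quad+4K\big(\la\beta,\zeta\ra-\alpha\tr N\big)+4K\la\beta,\dv N^t\ra+4\la\zeta,\dv N\ra-4\la\bn\alpha,\beta+K\zeta\ra-4K\la\theta,\bn\chi\ra.
\end{split}
\end{equation}
Next, $r^4|D_4\Psi|^2=H^2(|N|^2+|\zeta|^2+|\theta|^2)$. For a unit tangent vector $X$, we have
\begin{equation}\label{F}
F(X,JX)=\frac{K^2-1}{r^2}n,\qquad F(n,X)=\frac{K'}rJX,\qquad D_n\phi=h'n,\qquad D_X\phi=\frac{hK}rX.
\end{equation}
Therefore
\begin{equation}\label{curv}
\begin{split}
r^4\sum_{k<l}F_{kl}\cdot(a_k\times a_l)&=(K^2-1)\det N+rK'\big(\alpha\tr N-\la\beta,\zeta\ra\big)\\
&\quad+r^2h'\la J\zeta,\theta\ra+HK\big(\la\beta,J\theta\ra-\chi\tr(JN)\big).
\end{split}
\end{equation}

We now choose the variables which make the signs favorable:
$$
N=qI-pJ+JS,\qquad\beta=-Jb,\qquad\zeta=J\xi,
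$$
where $S$ is symmetric and trace free. Then $|N|^2=2p^2+2q^2+|S|^2$ and $\det N=p^2+q^2-\frac12|S|^2$. Inserting \eqref{ang} and \eqref{curv} in \eqref{wQ}, we obtain
\begin{equation}\label{polar}
\wQ_\kappa(\Psi)=\int_0^\infty\!\!\int_{\Sp}\Big(|\p_r(r\Psi)|^2+(\kappa-1)|\p_r\chi|^2+\frac{\mathcal W}{r^2}\Big)d\omega\,dr,
\end{equation}
where
\begin{align*}
\mathcal W&=\mathcal S+(\kappa-1)|\bn\chi|^2+2(3K^2-1+H^2)(p^2+q^2)+(3-K^2+H^2)|S|^2+2(1+K^2)\alpha^2\\
&\quad+(1+2K^2)|b|^2+(2+K^2+H^2)|\xi|^2+(\sigma-K^2+H^2)|\theta|^2+\big(2K^2+\kappa\lambda r^2(3h^2-1)\big)\chi^2\\
&\quad-4\la\bn p,Kb+\xi\ra-4G\la b,\xi\ra-4HK\la b,\theta\ra-4r^2h'\la\xi,\theta\ra-4K\la\theta,\bn\chi\ra-8HKp\chi\\
&\quad+4\la J\bn q-\dv S,Kb-\xi\ra+4\la J\bn\alpha,K\xi-b\ra-8G\alpha q.
\end{align*}

\subsection{Spherical harmonics} Let $Y$ run through a real orthonormal basis of spherical harmonics. If $Y$ has degree $j$, put $L=j(j+1)$ and
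$$
Y^{(1)}=\frac{\bn Y}{\sqrt L}\quad(j\ge1),\qquad Y^{(2)}=\sqrt{\frac2{L(L-2)}}\Big(\bn^2Y+\frac L2YI\Big)\quad(j\ge2).
$$
We use the following classical facts. The fields $Y^{(1)},JY^{(1)}$ form an orthonormal basis of the tangent vector fields, and $Y^{(2)},JY^{(2)}$ form one of the symmetric trace free tensors. They are eigenfields of $\bn^*\bn$, with eigenvalues $L-1$ and $L-4$ respectively. Moreover, $\dv Y^{(2)}=-\sqrt{(L-2)/2}\,Y^{(1)}$.

The {\it even block} attached to $Y$ consists of the perturbations with $q=\alpha=0$ and
$$
p=\frac{u_1}{\sqrt2}Y,\quad b=u_2Y^{(1)},\quad\xi=u_3Y^{(1)},\quad\theta=u_4Y^{(1)},\quad\chi=u_5Y,\quad S=u_6Y^{(2)},
$$
where $u_i=u_i(r)$. The function $u_6$ is absent if $j=1$, and only $u_1,u_5$ are present if $j=0$. We call a perturbation {\it odd} if $p=\chi=0$, the fields $b,\xi,\theta$ are series in the $JY^{(1)}$, and $S$ is a series in the $JY^{(2)}$.

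Every $\Psi\in C_c^\infty(\R^3\setminus\{0\})$ is the sum of its even blocks and of an odd part. This decomposition is made sphere by sphere and preserves smoothness. By \eqref{polar}, it is orthogonal for $\wQ_\kappa$. On an even block of degree $j$, the form $\wQ_\kappa$ equals
$$
\mathcal Q_j(u)=\int_0^\infty\Big(\sum_iV_iu_i'^2+\frac{W_j(u)}{r^2}\Big)dr,
$$
where $V_5=\kappa$, the other $V_i$ are $1$, and
\begin{equation}\label{Wj}
\begin{split}
W_j(u)&=\sum_id_iu_i^2-2\sqrt{2L}\,u_1(Ku_2+u_3)-4Gu_2u_3-4HKu_2u_4-4r^2h'u_3u_4\\
&\quad-4\sqrt L\,Ku_4u_5-4\sqrt2\,HKu_1u_5+2\sqrt{2(L-2)}\,u_6(Ku_2-u_3).
\end{split}
\end{equation}
The diagonal coefficients are
\begin{align*}
d_1&=L-1+3K^2+H^2,&d_2&=L+2K^2,\\
d_3&=L+1+K^2+H^2,&d_4&=L-1-K^2+H^2+\sigma,\\
d_5&=\kappa L+2K^2+\kappa\lambda r^2(3h^2-1),&d_6&=L-1-K^2+H^2.
\end{align*}

\section{Hardy equalities for the second variation}

In this section we write each part of $\wQ_\kappa$ as the integral of a nonnegative density. There are four cases.

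\subsection{Even blocks with $j=1$} Here $L=2$, and $\mathcal Q_1$ is the left hand side of \eqref{gst} for the connected graph on $\{1,\dots,5\}$ with edge weights
\begin{gather*}
c_{12}=2K,\qquad c_{13}=2,\qquad c_{15}=2\sqrt2HK,\qquad c_{23}=2G,\\
c_{24}=2HK,\qquad c_{34}=2r^2h',\qquad c_{45}=2\sqrt2K.
\end{gather*}
These are positive by \eqref{signs}, and so are the functions
\begin{equation}\label{f}
f_1=f_3=-K',\qquad f_2=\frac{1-K^2}r,\qquad f_4=hK,\qquad f_5=\frac{rh'}{\sqrt2}.
\end{equation}
By \eqref{F}, if $Y=n\cdot y$ is normalized, then $\Psi_y$ is the even block with $u=\sqrt2f$.

Let us check that $\cL f=0$. Differentiating \eqref{f} twice and using \eqref{ode}, we find
\begin{align*}
r^2f_1''&=(3K^2-1+H^2)f_1-2Kf_2-2r^2h'f_4,\\
r^2f_2''&=2(1+K^2)f_2-2(K+G)f_1-2HKf_4,\\
r^2f_4''&=(K^2-1+H^2+\sigma)f_4-2r^2h'f_1-2\sqrt2Kf_5,\\
\kappa r^2f_5''&=\big(2\kappa+2K^2+\kappa\lambda r^2(3h^2-1)\big)f_5-2\sqrt2HKf_1-2\sqrt2Kf_4.
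\end{align*}
The second and fourth lines say that $(\cL f)_2=(\cL f)_5=0$. The first gives $(\cL f)_1=(\cL f)_3=0$, because $\sqrt2HKf_5=r^2h'f_4$ and $Gf_2=Kf_2+(1-K^2)f_1$. The third gives $(\cL f)_4=0$, because $HKf_2=(1-K^2)f_4$. Hence \eqref{gst} becomes
\begin{equation}\label{j1}
\mathcal Q_1(u)=\int_0^\infty\cR(f,u)\,dr.
\end{equation}
As the graph is connected, $\cR(f,u)\equiv0$ only if $u$ is a constant multiple of $f$.

\subsection{Even blocks with $j\ge2$} Put $\ell=L-2\ge4$ and $\bar u=(u_1,\dots,u_5)$. Since $0<\sqrt L-\sqrt2\le\sqrt\ell$ and $\kappa\ge1$, \eqref{Wj} gives
\begin{equation}\label{diff}
\begin{split}
W_j(u)-W_1(\bar u)&\ge\ell\sum_{i=1}^6u_i^2+(1-K^2+H^2)u_6^2-4\sqrt\ell\,K|u_4u_5|\\
&\quad-2\sqrt{2\ell}\,|u_1||Ku_2+u_3|-2\sqrt{2\ell}\,|u_6||Ku_2-u_3|.
\end{split}
\end{equation}
The two terms subtracted in the last line add up to at most
$$
\ell(u_1^2+u_6^2)+2(Ku_2+u_3)^2+2(Ku_2-u_3)^2=\ell(u_1^2+u_6^2)+4K^2u_2^2+4u_3^2.
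$$
Also $4\sqrt\ell\,|u_4u_5|\le\ell(u_4^2+u_5^2)$. Therefore
$$
W_j(u)-W_1(\bar u)\ge(1-K^2)(4u_2^2+u_6^2)+\ell(1-K)(u_4^2+u_5^2)\ge0.
$$
If this difference vanishes, then $u_2=u_4=u_5=u_6=0$. Since $\sqrt{2\ell}<\ell$, \eqref{diff} then forces $u_1=u_3=0$. Thus
\begin{equation}\label{j2}
\mathcal Q_j(u)=\int_0^\infty\Big(\cR(f,\bar u)+\frac{W_j(u)-W_1(\bar u)}{r^2}\Big)dr,
\end{equation}
and the last term is positive definite in $u$ for each $r>0$.

\subsection{The even block with $j=0$} The graph now has the two vertices $1,5$ and the edge $c_{15}$. We apply \eqref{gst} to $rf=(rf_1,rf_5)$, which comes from the dilations. With $\cL$ the operator of this block, the above formulas for $f_1''$ and $f_5''$ give
\begin{align*}
(\cL(rf))_1&=2K(1-K^2)+2r^2K''=2H^2K,\\
\sqrt2\,(\cL(rf))_5&=4rK^2h-2\kappa r(r^2h')'=2\kappa\Lambda H.
\end{align*}
Hence
\begin{equation}\label{j0}
\mathcal Q_0(u)=\int_0^\infty\Big(\frac{2h^2K}{r|K'|}u_1^2+\frac{2\kappa\lambda h(1-h^2)}{rh'}u_5^2+\cR(rf,u)\Big)dr.
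\end{equation}

\subsection{Odd perturbations} Let $\mu=-K'/K$. By \eqref{signs}, $0<\mu<h$. With summation over repeated indices from $1$ to $3$, put $(\curl_Aa)_k=\epsilon_{kij}D_ia_j$.

\begin{lem}\label{bogo}
For any $a\in C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{odd}
Q_\kappa(a,0)=\int\Big[\,|\curl_Aa+\mu\,a\times n|^2+\frac{h^2-\mu^2}{r^2}\big(|\xi|^2+2|S|^2\big)\Big]dx.
\end{equation}
\end{lem}

\noindent{\bf Proof.} Let $B_k=\frac12\epsilon_{kij}F_{ij}$ and $w_k=\frac12\epsilon_{kij}a_i\times a_j$. By \eqref{Q},
$$
Q_\kappa(a,0)=\int\big(|\curl_Aa|^2+2B_k\cdot w_k+h^2|a^T|^2\big)dx.
$$
The equation for $K$ reads $\mu'=\mu^2-h^2+(1-K^2)/r^2$. Together with \eqref{F}, it gives
$$
B_k=-D_k(\mu n)-(h^2-\mu^2)n_kn.
$$
Moreover, $D_kw_k=(\curl_Aa)_j\times a_j$ and $n_k\,n\cdot w_k=r^{-2}\det N$. Integrating by parts,
$$
\int B_k\cdot w_k\,dx=\int\Big[\mu\,(\curl_Aa)_j\cdot(a_j\times n)-\frac{h^2-\mu^2}{r^2}\det N\Big]dx.
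$$
We conclude by completing the square, since $r^2|a^T|^2-2\det N=|\xi|^2+2|S|^2$. \qed

\medskip
Let $\Psi$ be odd and smooth in $\R^3\setminus\{0\}$. Define $\e$ by
\begin{equation}\label{eps}
\e^T=-\frac{J\theta}H,\qquad\e^n=\frac{2q-\dv\e^T}{2K}.
\end{equation}
Then $\phi\times\e=\eta$, so $\Psi-\cD\e=(\tilde a,0)$ for some $\tilde a$. By \eqref{DX}, the $N$-component of $\cD\e$ is $\bn\e^T+K\e^nI$. It has trace $2q$, and it is symmetric because $\e^T$ is a gradient. Hence the components $\tilde p,\tilde q$ of $\tilde a$ vanish.

If $\Psi$ has compact support in $\R^3\setminus\{0\}$, so has $\e$. Then \eqref{inv} and \eqref{odd} yield
\begin{equation}\label{odd2}
\wQ_\kappa(\Psi)\ge Q_\kappa(\Psi)=Q_\kappa(\tilde a,0)\ge0.
\end{equation}

\medskip
We can now combine the four cases.

\begin{prop}\label{pos}
For all $\lambda>0$ and $\kappa\ge1$, the forms $\wQ_\kappa$ and $Q_\kappa$ are nonnegative on $\cH$, and
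\begin{equation}\label{inf}
Q_\kappa(\Psi)=\inf\big\{\wQ_\kappa(\Psi-\cD\e):\ \e\in C_c^\infty(\R^3,\R^3)\big\}.
\end{equation}
\end{prop}

\noindent{\bf Proof.} By \eqref{j1}, \eqref{j2}, \eqref{j0}, \eqref{odd2} and density, $\wQ_\kappa\ge0$. The operator $\cG\cD=\sum_{k=1}^4D_k^2$ is the sum of the Laplacian and of a symmetric first order operator with bounded coefficients. So it is self-adjoint on $H^2(\R^3)$, with core $C_c^\infty(\R^3)$. An element of its kernel satisfies $D\e=0$. It has therefore constant length, and it vanishes. Thus $\cG\cD(C_c^\infty)$ is dense in $L^2$. By \eqref{inv},
$$
\wQ_\kappa(\Psi-\cD\e)=Q_\kappa(\Psi)+\|\cG\Psi-\cG\cD\e\|_{L^2}^2,
$$
which proves \eqref{inf}, and hence $Q_\kappa\ge0$. \qed

\section{Nondegeneracy and local minimality}

In this section $\kappa=1$, so $U$ is smooth. Constants may depend on $\lambda$. We shall use that $Dn=K\,dn$ decays exponentially with all its derivatives, and that
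\begin{equation}\label{sob}
\|\Psi\|_{L^6}+\|\Psi^T\|_{L^3}\le C\|\Psi\|,\qquad|a_k\times a_l|\le C|\Psi||\Psi^T|.
\end{equation}
The component $\e^n$ of a gauge parameter need not be bounded in terms of $\|\cD\e\|$. The next lemma separates it from the rest.

\begin{lem}\label{split}
Let $\e\in C^\infty(\R^3,\R^3)$ and $s=\|\cD\e\|<\infty$. Then $\cD\e\in\cN$. Moreover, $\e=\e_0+\gamma n$ with $\e_0,\gamma$ smooth, $\gamma=0$ for $r\le1$, and
\begin{equation}\label{splitest}
\|\e_0\|_{H^2}+\|\nabla^2\gamma\|_{L^2}+\|r^{-1}\nabla\gamma\|_{L^2}+\|r^{-2}\gamma\|_{L^2}+\|r^{-1/2}\gamma\|_{L^\infty}\le Cs.
\end{equation}
\end{lem}

\noindent{\bf Proof.} Write $\cD\e=(a,\eta)$. Away from the origin,
\begin{equation}\label{three}
\e^T=\frac{\eta\times n}h,\qquad D_i\e^T=a_i^T-\e^nD_in-(\e\cdot D_in)n,\qquad\p_i\e^n=a_i^n+\e\cdot D_in.
\end{equation}
On the shell $\{1<r<2\}$, $|Dn|$ is bounded from below. So the first two relations bound the $L^2$ norm of $\e$ there by $Cs$. Since $\big|\nabla|\e|\big|\le|a|\in L^6$, Morrey's inequality gives $|\e|\le Cs(1+r)^{1/2}$ in $\R^3$. From $\nabla\e=a-A\times\e$, we deduce that the norm of $\e$ in $H^2(\{r<3\})$ and that of $\e\otimes Dn$ in $H^1(\{r>1\})$ are at most $Cs$.

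Let $\vartheta(r)$ be smooth, with $\vartheta=0$ for $r\le1$ and $\vartheta=1$ for $r\ge2$, and set $\gamma=\vartheta\e^n$. Then \eqref{three} bounds the first three terms of \eqref{splitest}. The fourth is at most twice the third, by Hardy's inequality along the rays. The fifth has already been bounded.

Finally, $(1-\vartheta(r/R))\e\in C_c^\infty$. By \eqref{splitest} and dominated convergence, $\|\cD(\vartheta(r/R)\e)\|\to0$ as $R\to\infty$. Hence $\cD\e\in\cN$. \qed

\subsection{Proof of Theorem \ref{thm1}} By \eqref{j1}, $\mathcal Q_1(\vartheta_mf)=\int_0^\infty|f|^2\vartheta_m'^2\,dr\to0$, so $\wQ_1(\Psi_y)=0$. As $0\le Q\le\wQ_1$, the zero set of $Q$ is a closed subspace which contains the $\Psi_y$. By \eqref{inv}, it contains $\cN$.

Next, let $\cN_0$ be the null space of $\wQ_1$. We claim that $\cN_0\subset\cN$. Any $\Psi\in\cN_0$ is smooth, since it solves an elliptic system with principal part $-\Delta$ and smooth coefficients. We have $\wQ_1(\vartheta_m\Psi)\to0$, and $\vartheta_m=1$ on any given compact subset of $(0,\infty)$ for large $m$. Therefore all the nonnegative densities of section 4 vanish identically for $\Psi$. By \eqref{j2} and \eqref{j0}, the even blocks with $j\ne1$ are zero. By \eqref{j1}, those with $j=1$ add up to some $\Psi_y$. After subtracting it, we may assume that $\Psi$ is odd.

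Write $\Psi-\cD\e=(\tilde a,0)$ as in \eqref{eps}, so that $\tilde p=\tilde q=0$. The density in \eqref{odd} vanishes, and $h>\mu$. Hence $\tilde\xi=\tilde S=0$, that is, $\tilde a=\omega\,n$ for a real $1$-form $\omega$. It follows also that $\curl_A\tilde a=0$. The part of this equation orthogonal to $n$ is $K\,dn\wedge\omega=0$. Since $dn$ has rank two, $\omega=0$. Thus $\Psi=\cD\e$ in $\R^3\setminus\{0\}$.

Now $\big|\nabla|\e|\big|\le|a|$, so $\e$ is bounded near the origin. The equation $\nabla\e=a-A\times\e$ shows that it extends to a Lipschitz map there, and then to a smooth one. By Lemma \ref{split}, $\Psi\in\cN$. This proves the claim.

It remains to prove coercivity. Hardy's inequality applied to $|\Psi|$ gives $\|\Psi/r\|_{L^2}\le2\|D\Psi\|_{L^2}$, hence also $\|\nabla\Psi\|_{L^2}\le C\|D\Psi\|_{L^2}$. Consider the remaining terms of \eqref{wQ} for $r\ge R$, with $R$ large. We have $|D_4\Psi|^2+P_1(\eta)\ge c(|a^T|^2+|\eta|^2)$, whereas by \eqref{sob} the curvature term is at most $CR^{-1}(r^{-2}|\Psi|^2+|\Psi^T|^2)$ in absolute value. Consequently,
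$$
\wQ_1(\Psi)\ge c\|\Psi\|^2-C\int_{\{r<R\}}|\Psi|^2dx.
$$
The last form is compact on $\cH$. So the nonnegative operator representing $\wQ_1$ on $\cH$ is Fredholm, and
$$
\wQ_1(\Psi)\ge c\,\dist(\Psi,\cN_0)^2\ge c\,\dist(\Psi,\cN)^2.
$$
The right hand side does not change if $\Psi$ is replaced by $\Psi-\cD\e$. Hence \eqref{main} follows from \eqref{inf}. \qed

\subsection{Proof of Theorem \ref{thm2}} By \eqref{sob}, $E(U+\cdot)$ is a continuous polynomial of degree four on $\cH$. Its linear part vanishes, so
\begin{equation}\label{taylor}
E(U+\Psi)-E(U)=\tfrac12Q(\Psi)+O(\|\Psi\|^3)\quad\mbox{for }\|\Psi\|\le1.
\end{equation}
We will show that
\begin{equation}\label{orbit}
d(\Psi)\le C\big(\dist(\Psi,\cN)+\|\Psi\|^2\big)\quad\mbox{for }\|\Psi\|\le1.
\end{equation}
Let us first see that this suffices. If $d(\Psi)=0$, then $E(U+\Psi)=E(U)$ by invariance and continuity. Otherwise we can move $U+\Psi$ by an element of $\Gamma$ so that $\|\Psi\|\le2d(\Psi)\le2s_0$. For small $s_0$, \eqref{orbit} gives $\dist(\Psi,\cN)\ge d(\Psi)/(2C)$. The theorem then follows from \eqref{main} and \eqref{taylor}.

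To prove \eqref{orbit}, let $s=\|\Psi\|\in(0,1]$ and $\varrho=\dist(\Psi,\cN)+s^2\le2s$. We write $O(\varrho)$ for an element of $\cH$ of norm at most $C\varrho$. There are $y\in\R^3$ and $\e\in C_c^\infty$ with $\Psi=\cD\e+\Psi_y+O(\varrho)$. The component $\eta^n$ of $\cD\e+\Psi_y$ is $h'\,n\cdot y$. Hence $|y|\le Cs$, and then $\|\cD\e\|\le Cs$. Split $\e=\e_0+\gamma n$ by Lemma \ref{split}. We remove $\e_0$, $\gamma$ and $y$ in this order.

For a smooth map $v$, let $g_v=\exp(v\times\cdot)$. This gauge transformation acts affinely on the fields, and $\frac d{dt}(g_{tv}\cdot U)=-g_{tv}\cD v$. Therefore, for any perturbation $\Xi$,
\begin{equation}\label{act}
g_v\cdot(U+\cD v+\Xi)=U+g_v\Xi+\int_0^1(g_v-g_{tv})\cD v\,dt.
\end{equation}

As $H^2\subset L^\infty\cap W^{1,3}$, \eqref{sob} gives $\|(g_{t\e_0}-1)\Xi\|\le Cs\|\Xi\|$ for $t\in[0,1]$. By \eqref{act}, $g_{\e_0}$ maps $U+\Psi$ to $U+\cD(\gamma n)+\Psi_y+O(\varrho)$.

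Next, $(g_{t\gamma n}-1)\Xi=(\cos t\gamma-1)\,\Xi^T+\sin t\gamma\;n\times\Xi^T$. We have $\|\nabla\gamma\|_{L^6}\le Cs$ and $|\gamma|\le Csr^{1/2}$ by \eqref{splitest}. So H\"older's inequality gives
$$
\|g_{t\gamma n}\Xi\|\le C\|\Xi\|,\qquad\|(g_{t\gamma n}-1)\Xi\|\le Cs\|r\,\Xi^T\|_{H^1(\{r>1\})}.
$$
For $\Xi=\cD(\gamma n)$ we have $\Xi^T=(\gamma Dn,0)$, and $\Psi_y^T$ decays exponentially by \eqref{F}. In both cases the last norm is at most $Cs$. By \eqref{act}, $g_{\gamma n}$ takes our field to $U+\Psi_y+O(\varrho)$.

Finally, let $\Pi_y(x)\in SO(3)$ be the parallel transport for $A$ along the segment from $x+y$ to $x$. Let $\tau_y\in\Gamma$ be the translation by $y$ followed by the gauge transformation $\Pi_y$. Its linear part is $T_y\Xi=\Pi_y\,\Xi(\cdot+y)$. The operators $T_y$ are uniformly bounded on $\cH$ for bounded $y$, because
$$
|\Pi_y-1|+|\nabla\Pi_y|+|n(\cdot+y)-n|\le\frac C{1+r}.
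$$
The family $(\tau_{ty})_{t\in\R}$ is a one-parameter group, with $\frac d{dt}(\tau_{ty}\cdot U)=T_{ty}\Psi_y$ and $\frac d{dt}T_{ty}\Psi_y=T_{ty}D_y\Psi_y$. Hence
$$
\tau_{-y}\cdot(U+\Psi_y+\Xi)=U+T_{-y}\Xi+\int_0^1(T_{-y}-T_{-ty})\Psi_y\,dt.
$$
Since $\|D_y\Psi_y\|\le C|y|^2$, the integral has norm at most $Cs^2$. We have thus reached $U+O(\varrho)$, which proves \eqref{orbit}. \qed

\section{Stability of the electroweak monopole}

The static bosonic fields of the Weinberg--Salam model are an $SU(2)$ connection $A$, an abelian connection $\mathcal B$ and a $\mathbb C^2$-valued Higgs field $\Phi$. With $\tau$ the Pauli matrices, let $\mathbf D\Phi=(d-\frac i2A\cdot\tau-\frac i2\mathcal B)\Phi$. In suitable units, the energy is
$$
E_{\rm ew}=\frac12\int\Big(\sum_{i<j}|F_{ij}|^2+\cot^2\theta_W\,|d\mathcal B|^2+4|\mathbf D\Phi|^2+2\lambda(|\Phi|^2-1)^2\Big)dx.
$$
Here $\theta_W$ is the mixing angle, and $\lambda>0$ is proportional to the square of the Higgs mass. Where $\Phi\ne0$, put
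$$
\rho=|\Phi|,\qquad\psi=\Phi/\rho,\qquad\nu=\psi^\dagger\tau\psi\in\Sp,\qquad\mathcal Z=2i\,\psi^\dagger\mathbf D\psi.
$$
Splitting $\mathbf D\psi$ along $\psi$ and its orthogonal complement gives the standard identity
$$
4|\mathbf D\Phi|^2=4|\nabla\rho|^2+\rho^2|D\nu|^2+\rho^2|\mathcal Z|^2.
$$
By \eqref{Ek}, we have therefore, at the level of densities,
\begin{equation}\label{ew}
E_{\rm ew}=E_4(A,\rho\nu)+\frac12\int\rho^2|\mathcal Z|^2dx+\frac{\cot^2\theta_W}2\int|d\mathcal B|^2dx.
\end{equation}

The Cho--Maison monopole is defined in $\R^3\setminus\{0\}$ by two conditions: $(A,\rho\nu)$ is the field \eqref{U} with $\kappa=4$, and $\mathcal Z=0$. Then $\mathcal B$ is a Dirac monopole. It is a connection on a nontrivial bundle, and $d\mathcal B$ is up to sign the pullback of the area form of $\Sp$. The last integral in \eqref{ew} diverges at the origin, but its variations supported away from the origin are well defined.

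\medskip\noindent
{\bf Proof of Theorem \ref{thm4}.} The monopole is a critical point of each of the three terms in \eqref{ew}. For the first this is \eqref{ode}, for the second it follows from $\mathcal Z=0$, and for the third from $d^*d\mathcal B=0$. So the second variation of each term depends only on the first variations of its arguments. Given a perturbation in $C_c^\infty(\R^3\setminus\{0\})$, let $\Psi$, $\dot{\mathcal Z}$ and $\dot{\mathcal B}$ be the first variations of $(A,\rho\nu)$, $\mathcal Z$ and $\mathcal B$. The second variation of $E_{\rm ew}$ equals
$$
Q_4(\Psi)+\int\big(h^2|\dot{\mathcal Z}|^2+\cot^2\theta_W\,|d\dot{\mathcal B}|^2\big)dx,
$$
which is nonnegative by Proposition \ref{pos}. \qed

\section{Further remarks}

\subsection{} In the temporal gauge, the time dependent Yang--Mills--Higgs equations linearized at $U$ take the form $\p_t^2\Psi+\mathbf L\Psi=0$, together with Gauss' law. Here $\mathbf L$ is the operator associated with $Q$. Theorem \ref{thm1} therefore excludes exponentially growing modes in $H^1$, for every $\lambda>0$. We have not addressed the nonlinear evolution.

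\subsection{} Theorem \ref{thm2} is a local statement. We do not prove that $U$ has the least energy among all fields of charge one when $\lambda>0$. Theorem \ref{thm3} shows that \eqref{ode} offers no other candidate, and Theorem \ref{thm2} shows that a field of lower energy would have to lie at a definite distance from all translates and gauge transforms of $U$.

\end{document}
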